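\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\BB{\mathcal{B}}
\def\NN{\mathcal{N}}
\def\ZZ{\mathcal{Z}}
\def\ee{\mathbf{e}}
\def\Cov{\mathrm{Cov}}

\begin{document}

\title[Infinite lattices of coupled standard maps]
{Exponential mixing and diffusion for infinite lattices of coupled standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider standard maps (kicked rotors) on $\Z^d$, $d\ge1$, with
nearest-neighbor sine coupling of strength $K$ and an arbitrary on-site force.
For every $K>44$, we prove that the product Lebesgue measure is exponentially
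mixing of all orders, and that the rescaled momenta converge to a non-degenerate
Brownian motion. The diffusion coefficient agrees with the random phase
approximation up to a relative error $O(K^{-1/2})$. No noise is added and no
parameters are excluded. The proof rests on anisotropic norms which weigh each
Fourier mode by its frequency at the edge of its spatial support.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$, let $d\ge1$, and let $\mu$ be the Haar probability measure on
$X=\T^{\Z^d}\times\T^{\Z^d}$. A point $(\theta,p)\in X$ assigns an angle
$\theta_x$ and a momentum $p_x$ to each site $x\in\Z^d$. Given $K>0$ and a
continuous function $g:\T\to\R$ of zero mean, put
\begin{equation}\label{force}
F_x(\theta)=K\sum_{|y-x|=1}\sin(\theta_y-\theta_x)+g(\theta_x),
\end{equation}
and define $T:X\to X$ by
\begin{equation}\label{map}
T(\theta,p)=\bigl(\theta+p+F(\theta),\ p+F(\theta)\bigr).
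\end{equation}
This homeomorphism preserves $\mu$. If $g$ is a multiple of the sine, it is a
lattice of coupled Chirikov standard maps. If $d=1$ and $g=0$, it is the chain of
Kaneko and Konishi \cite{KK}.

For large $K$, one expects that the angles at distant times are almost
independent, so that each momentum behaves like a random walk with steps $F_x$.
This is the random phase approximation of Chirikov \cite{Ch}, and it is in good
agreement with simulations of the lattice \cite{KK,No,RCD}. The purpose of this
paper is to prove it for the infinite system. The difficulty is that $T$ is not
uniformly hyperbolic, however large $K$ is. For instance, if $g=0$ and
$0<dK\cos\alpha<1$, then $\theta_x=\alpha(x_1+\dots+x_d)$, $p=0$ is a fixed
point at which the whole $\ell^2$ spectrum of $DT$ lies on the unit circle.

We write $\Cov(u,v)=\int uv\,d\mu-\int u\,d\mu\int v\,d\mu$. The Fourier
coefficients $\hat u(\zeta)$ of $u\in L^2(\mu)$ are indexed by finitely supported
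integer vectors $\zeta$, and we set
\[
\|u\|_*^2=\sum_\zeta|\zeta|_\infty^{1/2}\,|\hat u(\zeta)|^2 .
\]
Thus $\|u\|_*\le\|\nabla u\|_{L^2}$ for $C^1$ functions of finitely many
variables. For an integer $R\ge0$, let $L^\infty_R$ be the space of bounded
measurable functions on $X$ which depend only on the sites of the slab
$\{x\in\Z^d:|x_1|\le R\}$. Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge1$, let $g$ be as above, and suppose that $K>44$. Put
$\rho_K=(44/K)^{1/4}$.
\begin{enumerate}
\item (Sobolev observables) For all $u,v\in L^2(\mu)$ with
$\|u\|_*,\|v\|_*<\infty$, and all $t\ge0$,
\[
|\Cov(u\circ T^t,v)|\le 2K^{1/4}\rho_K^{\,t}\,\|u\|_*\|v\|_* .
\]
\item (Random phases) If $u,v\in L^2(\mu)$ depend only on $\theta$, then for
all $t\ge0$,
\[
|\Cov(u\circ T^t,v)|\le\rho_K^{\,t}\,\|u\|_{L^2}\|v\|_{L^2}.
\]
\item (Multiple mixing) There are $\vartheta=\vartheta(K)<1$ and $C_R=C_R(K)$
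such that, for all $u_0,\dots,u_N\in L^\infty_R$, all integers
$t_0\le\dots\le t_N$, and $1\le i\le N$,
\[
\Bigl|\Cov\Bigl(\prod_{j<i}u_j\circ T^{t_j},\ \prod_{j\ge i}u_j\circ T^{t_j}\Bigr)\Bigr|
\le C_R^{N+1}\,\vartheta^{\,t_i-t_{i-1}}\prod_{j=0}^N\|u_j\|_{L^\infty}.
\]
\end{enumerate}
In particular, $(T,\mu)$ is ergodic and mixing of all orders.
\end{theorem}

None of the constants depends on $d$ or on $g$. Those in (1) and (2) do not
depend on the number or position of the sites involved in $u$ and $v$.

\smallskip

{\bf Diffusion of the momenta.}
Let $(\theta(0),p(0))$ be distributed according to $\mu$. Represent $p_x(0)$ in
$[-\pi,\pi)$, and follow the momenta on the real line:
\[
p_x(t)=p_x(0)+\sum_{s=0}^{t-1}F_x\circ T^s .
\]
We interpolate linearly between integer times. By Theorem \ref{main}, the
Green--Kubo series
\[
\sigma_{xy}=\sum_{t\in\Z}\int F_x\cdot F_y\circ T^t\,d\mu
\]
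converges absolutely.

\begin{theorem}\label{diffusion}
Suppose that $K>44$, and let $\Lambda\subset\Z^d$ be finite. Then the matrix
$\sigma=(\sigma_{xy})_{x,y\in\Lambda}$ is positive definite. As $N\to\infty$, the
process $\tau\mapsto(N^{-1/2}p_x(N\tau))_{x\in\Lambda}$ converges in law in
$C([0,1],\R^\Lambda)$ to Brownian motion with covariance $\sigma$. Moreover
$\int p_x(t)^2\,d\mu=\sigma_{xx}t+O(1)$, and
\begin{equation}\label{quasilinear}
\Bigl|\frac{\sigma_{xx}}{dK^2+\|g\|_{L^2}^2}-1\Bigr|\le\frac{\rho_K^2}{1-\rho_K}.
\end{equation}
\end{theorem}

The denominator in (\ref{quasilinear}) is $\int F_x^2\,d\mu$, which is the value
predicted by the random phase approximation.

\smallskip

{\bf Singular initial states.}
For the chain, Theorem \ref{main} also gives convergence to $\mu$ from states
which are out of equilibrium at every site.

\begin{corollary}\label{singular}
Let $d=1$. Let $\nu$ be a probability measure on $X$ whose marginal on the sites
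$|x|\le N$ has a $C^1$ density $D_N$, with $\|\nabla D_N\|_{L^2}\le CA^N$ for all
$N$ and some $A\ge1$. If $K>44A^4$, then
\[
\int u\circ T^t\,d\nu=\int u\,d\mu+O\bigl((A\rho_K)^t\bigr)
\]
for every $C^1$ function $u$ of finitely many variables.
\end{corollary}

For example, if the pairs $(\theta_x,p_x)$ are independent under $\nu$, with a
common $C^1$ density $D$, then any $A>\|D\|_{L^2}^2$ will do. Such a measure is
singular with respect to $\mu$ unless $D\equiv1$.

\smallskip

{\bf Stability.}
The proofs use only one property of the forces. Let $\ee=(1,0,\dots,0)$. Suppose
that each $F_x$ is a continuous real function of the $\theta_y$ with $|y-x|\le1$.
Suppose also that, for $y=x\pm\ee$ and for all values of the other angles,
\begin{equation}\label{hyp}
\Bigl|\frac1{2\pi}\int_\T e^{i\ell F_x(\theta)-ik\theta_y}\,d\theta_y\Bigr|^2
\le\frac1{\kappa|\ell|}
\quad\mbox{for all $k,\ell\in\Z$ with $\ell\ne0$, $|k|\le\frac{\kappa|\ell|}2$,}
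\end{equation}
where $\kappa\ge52$. Since $(1+8^{1/4})^4<52$, we have
\begin{equation}\label{rho}
\rho:=(1+8^{1/4})\,\kappa^{-1/4}<1 .
\end{equation}
We prove Theorem \ref{main} for all such forces, with $\rho$ in place of $\rho_K$,
with $(2\kappa)^{1/4}$ in place of $2K^{1/4}$, and with $\vartheta$ and $C_R$
determined by $\kappa$. If the $F_x$ have zero mean, we also get all of
Theorem~\ref{diffusion} except (\ref{quasilinear}). The forces need not be
translation invariant or Hamiltonian.

In Appendix \ref{check} we show that (\ref{force}) satisfies (\ref{hyp}) with
$\kappa=6K/5$. For $K>44$ this gives $\kappa>52$, $\rho\le\rho_K$ and
$(2\kappa)^{1/4}\le2K^{1/4}$. We also show there that, for large $K$, condition
(\ref{hyp}) survives nearest-neighbor perturbations of $C^2$ size $K/10$.

\smallskip

{\bf Organization of the paper.}
The norms are introduced in Section \ref{norms}. Section~\ref{prelim} splits the
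Koopman operator into a family of multiplication operators. The only oscillatory
estimate that we need concerns functions on the circle (Section \ref{circle}),
and it yields the contraction inequality of Section \ref{contraction}. In
Section \ref{local} we construct a space on which there is a spectral gap and on
which $L^\infty_R$ acts by multiplication. The results above are deduced in
Section \ref{proofs}.

\smallskip

{\bf Comments.}
A single standard map is not ergodic for a residual set of large parameters,
because it has elliptic islands (Duarte \cite{Du}). Positivity of its metric
entropy at large parameters is the subject of two recent preprints \cite{OA,Sl}.
Decay of correlations has been proved after adding noise, by Blumenthal, Xue and
Young \cite{BXY} and by Liu and Shi \cite{LS}. Limit theorems are known when the
parameter tends to infinity together with the time \cite{Bl,BDZ}. For finitely
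many coupled standard maps with noise, Blumenthal, Xue and Yang \cite{BXYa}
estimated the Lyapunov exponents.

For infinite lattices, mixing is known for weakly coupled uniformly hyperbolic
maps (Pesin and Sinai \cite{PS}). Correlations can also be computed exactly in
models with a duality between space and time, see Christopoulos, De Luca,
Kovrizhin and Prosen \cite{CDKP} and Lakshminarayan \cite{La}. The map
(\ref{force})--(\ref{map}) belongs to neither class. To our knowledge, even the
ergodicity of $\mu$ was not known for any value of $K$.

Anisotropic spaces for hyperbolic maps of finite smoothness were introduced by
Blank, Keller and Liverani \cite{BKL}. We use the device of Baladi and Tsujii
\cite{BT}, who weigh Fourier modes by a positive power of the frequency on one
cone and by a negative power on another. Here the two cones are replaced by two
classes of modes defined by their spatial support, and there is no compactness
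argument. The expansion of the dynamics of Fourier modes in Bessel functions is
due to Rechester, Rosenbluth and White \cite{RRW}. Following the edge of the
support of an observable is familiar from dual-unitary circuits \cite{BKP} and
their classical analogues, where an advancing edge can never turn back. In our
setting it can turn back, and the point is that the amplitude for doing so
decreases with the frequency at the edge. The passage from a spectral gap to
limit theorems is the method of Nagaev and Guivarc'h \cite{HH}.

We prove nothing for $K\le44$, and we do not expect this threshold to be sharp.
On a periodic lattice of side $L$, the motion of one rotor has the same law as on
$\Z^d$ as long as $2t+1<L$, so our estimates apply up to that time. They say
nothing about the limit $t\to\infty$ at fixed $L$.

\section{Definition of the weighted norms}\label{norms}

Until the end of Section \ref{proofs} we assume (\ref{hyp}) with $\kappa\ge52$.
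We use the coordinates $a=\theta-p$ and $b=\theta$, which are the angles at two
consecutive times. The measure $\mu$ is still the Haar measure, and
\[
T(a,b)=(b,\ \Phi(b)-a),\qquad\Phi(b)=2b+F(b).
\]
Let $\ZZ$ be the set of finitely supported maps $\Z^d\to\Z$. For $m,n\in\ZZ$, let
$\hat u(m,n)$ be the coefficient of $e^{i(m\cdot a+n\cdot b)}$ in
$u\in L^2(\mu)$. Given $w:\ZZ\times\ZZ\to(0,\infty)$, put
\[
\|u\|_w^2=\sum_{m,n}w(m,n)\,|\hat u(m,n)|^2 .
\]

Let $\prec$ be the lexicographic order on $\Z^d$, in which first coordinates are
compared first. The largest neighbor of $x$ is then $x+\ee$. For
$n\in\ZZ\setminus\{0\}$, the {\it front} $r(n)$ is the largest site in the
support of $n$. We write $j(n)\in\Z$ for the first coordinate of $r(n)$, and
$\ell(n)=n_{r(n)}\ne0$ for the frequency at the front. By convention, $r(0)$ is
smaller than every site.

For integers $k\ne0$, and for real $c\ge1$ and $s\ge0$, set
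\[
h(k)=\kappa^{1/4}|k|^{1/2},\qquad
\varphi_c(s)=\frac{1+cs}{c+s},\qquad\varphi_\infty(s)=s .
\]
The function $\varphi_c$ is a smooth truncation of $s$ to the interval $[1/c,c]$.
A {\it cutoff} $\mathbf c=(c_j)_{j\in\Z}$ is either a non-decreasing sequence in
$[1,\infty)$, or the constant sequence $\infty$. To a cutoff we associate the
numbers
\[
\omega(n)=\varphi_{c_{j(n)}}\bigl(h(\ell(n))\bigr)\ge1\qquad(n\ne0),
\]
and the weight
\begin{equation}\label{weight}
w_{\mathbf c}(m,n)=
\begin{cases}
1/\omega(n),&\mbox{if $r(m)\prec r(n)$;}\\
1,&\mbox{if $r(m)=r(n)$;}\\
\omega(m),&\mbox{if $r(m)\succ r(n)$.}
\end{cases}
\end{equation}
The first case describes an advancing front, and the third a retreating one.

\begin{remark}
For the forces (\ref{force}), an advancing front with frequency $\ell$ creates
the frequency $k$ at the next site with an amplitude of modulus $|J_k(K\ell)|$.
Typically $|k|$ is of order $K|\ell|$, so that the norm associated to $w_\infty$
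decreases by a factor of order $K^{-1/4}$. The front fails to advance only if
$k=0$. This has amplitude $O(|K\ell|^{-1/2})$, which pays for the change of
$\sqrt{w_\infty}$ from $h(\ell)^{-1/2}$ to $h(\ell)^{1/2}$. Claims (1) and (2) of
Theorem \ref{main} use only $w_\infty$. Finite cutoffs are needed for claim (3)
and for Theorem \ref{diffusion}.
\end{remark}

\section{Preliminaries}\label{prelim}

Call a weight $w$ {\it admissible} if $\inf_mw(m,n)>0$ for each $n$, and
\[
w(n,m)=1/w(m,n),\qquad w(-m,n)=w(m,-n)=w(m,n).
\]
The weights (\ref{weight}) are admissible. Indeed $w_{\mathbf c}(m,0)\ge1$, and
\begin{equation}\label{lower}
w_{\mathbf c}(m,n)\ge1/\omega(n)\quad\mbox{for all $m$ and all $n\ne0$.}
\end{equation}

Let $Uu=u\circ T$ and $E=L^2(\T^{\Z^d})$. Expand $u\in L^2(\mu)$ in the variable
$b$ alone, as $u=\sum_nu_n(a)e^{in\cdot b}$ with $u_n\in E$. Then
\begin{equation}\label{koopman}
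Uu(a,b)=\sum_ne^{-in\cdot a}\,(M_nu_n)(b),
\end{equation}
where $M_n$ is the unitary operator of multiplication by $e^{in\cdot\Phi}$ on $E$.

For an admissible weight $w$, let $W_n$ be the Fourier multiplier on $E$ with
symbol $m\mapsto w(m,n)$. Its inverse is bounded, and we put
\[
\NN_n(w)=\bigl\|W_n^{-1/2}M_nW_n^{-1/2}\bigr\|_{E\to E}.
\]
We have $\|u\|_w^2=\sum_n\|W_n^{1/2}u_n\|^2$. Since $w(-n,n')=1/w(n',n)$,
formula (\ref{koopman}) gives, for every $u\in L^2(\mu)$ with $\|u\|_w<\infty$,
\begin{equation}\label{fibers}
\|Uu\|_w^2=\sum_n\|W_n^{-1/2}M_nu_n\|^2
\le\sum_n\NN_n(w)^2\,\|W_n^{1/2}u_n\|^2 .
\end{equation}
Note that $M_0$ is the identity, so that $\NN_0(w_{\mathbf c})=1$. If
$\int u\,d\mu=0$, then $u_0$ has zero mean, and $\NN_0(w)$ may be replaced in
(\ref{fibers}) by
\[
\NN_0'(w)=\sup_{m\ne0}\,1/w(m,0).
\]

We next list some properties of $\varphi_c$ for $1\le c<\infty$. It is
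non-decreasing, with values in $[1/c,c]$, and $\varphi_c(1/s)=1/\varphi_c(s)$.
For $s\ge1$, the number $\varphi_c(s)=\varphi_s(c)$ is also non-decreasing in $c$.
Define
\[
q=\rho^{-2}>1,\qquad\lambda=1/\varphi_q(\kappa^{1/4})<1 .
\]
A direct computation shows that
$\varphi_c(s/q)=\varphi_{qc}(s)/\varphi_q(cs)$. Hence
\begin{equation}\label{gain}
\varphi_c(s/q)\le\lambda\,\varphi_{qc}(s)\quad
\mbox{for $c\ge1$ and $s\ge\kappa^{1/4}$.}
\end{equation}
Finally, $\varphi_c(s)=c-(c^2-1)(c+s)^{-1}$, and inversion reverses the order of
positive operators. So, for self-adjoint operators $A$ and $B$, possibly
unbounded,
\begin{equation}\label{monotone}
0\le A\le B\ \mbox{ as quadratic forms}\quad\Longrightarrow\quad
\varphi_c(A)\le\varphi_c(B).
\end{equation}

\section{An estimate on the circle}\label{circle}

Fix an integer $\ell\ne0$ and a measurable function $\psi:\T\to\C$ such that
$|\psi|\equiv1$ and
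\begin{equation}\label{psi}
|\hat\psi(k)|^2\le\frac1{\kappa|\ell|}\quad\mbox{for $|k|\le\frac{\kappa|\ell|}2$.}
\end{equation}
Let $V$ be the unitary operator of multiplication by $\psi$ on $L^2(\T)$. For
$1\le c\le c'\le\infty$, let $H_{c,c'}$ be the Fourier multiplier on $L^2(\T)$
with symbol
\[
H_{c,c'}(0)=1/\varphi_c(h(\ell)),\qquad
H_{c,c'}(k)=\varphi_{c'}(h(k))\quad\mbox{for $k\ne0$.}
\]

\begin{lemma}\label{onesite}
We have
\[
\bigl\|H_{c,c'}^{-1/2}\,V\,H_{c,c'}^{-1/2}\bigr\|\le
\begin{cases}
\rho,&\mbox{if $c=c'=\infty$;}\\
1,&\mbox{if $c\le c'<\infty$;}\\
\lambda^{1/2},&\mbox{if $q^2c\le c'<\infty$.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Put $B=\kappa|\ell|/2$. By (\ref{psi}) and Parseval's identity,
\[
\sum_{0<|k|\le s}|\hat\psi(k)|^2\le\min\{1,s/B\}\quad\mbox{for all $s>0$.}
\]
Writing $|k|^{-1/2}=\frac12\int_{|k|}^\infty s^{-3/2}ds$, we get
\begin{equation}\label{moment}
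\sum_{k\ne0}|k|^{-1/2}|\hat\psi(k)|^2
\le\frac12\int_0^\infty s^{-3/2}\min\{1,s/B\}\,ds
=\frac2{\sqrt B}=\Bigl(\frac8{\kappa|\ell|}\Bigr)^{1/2}.
\end{equation}

Let $H=H_{\infty,\infty}$. Split $L^2(\T)$ into the constants and the functions
of zero mean, and view $H^{-1/2}VH^{-1/2}$ as a $2\times2$ block matrix. The
diagonal block on the constants has norm
$h(\ell)|\hat\psi(0)|\le\kappa^{-1/4}$. The other diagonal block has norm at most
$1/h(1)=\kappa^{-1/4}$, because $V$ is unitary. By (\ref{moment}), each
off-diagonal block has squared norm
\[
h(\ell)\sum_{k\ne0}\frac{|\hat\psi(k)|^2}{h(k)}
\le|\ell|^{1/2}\Bigl(\frac8{\kappa|\ell|}\Bigr)^{1/2}
=\Bigl(\frac8\kappa\Bigr)^{1/2}.
\]
The norm of the whole matrix is thus at most $\kappa^{-1/4}+(8/\kappa)^{1/4}=\rho$.
This is the first bound. It says that $V^*H^{-1}V\le H/q$ as quadratic forms.

Now let $c\le\gamma\le c'<\infty$. Since $h\ge1$, comparison of the symbols gives
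\[
H_{c,c'}^{-1}\le\varphi_\gamma(H^{-1}),\qquad\varphi_\gamma(H)\le H_{c,c'} .
\]
Using the unitarity of $V$, and then (\ref{monotone}), we find
\begin{equation}\label{sandwich}
V^*H_{c,c'}^{-1}V\le V^*\varphi_\gamma(H^{-1})V
=\varphi_\gamma(V^*H^{-1}V)\le\varphi_\gamma(H/q).
\end{equation}
The right hand side is at most $\varphi_\gamma(H)\le H_{c,c'}$. This proves the
second bound.

If $c'\ge q^2c$, choose $\gamma=qc$. For $k\ne0$, (\ref{gain}) gives
\[
\varphi_{qc}(h(k)/q)\le\lambda\varphi_{q^2c}(h(k))\le\lambda H_{c,c'}(k).
\]
For $k=0$, we apply (\ref{gain}) with $s=qh(\ell)$ and obtain
\[
\varphi_{qc}\Bigl(\frac1{qh(\ell)}\Bigr)=\frac1{\varphi_{qc}(qh(\ell))}
\le\frac\lambda{\varphi_c(h(\ell))}=\lambda H_{c,c'}(0).
\]
So the right hand side of (\ref{sandwich}) is at most $\lambda H_{c,c'}$, which
is the third bound.
\end{proof}

\section{A contraction inequality}\label{contraction}

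We now apply Lemma \ref{onesite} at the site just ahead of the front. The sites
behind it enter the argument only through the unitarity of $M_n$.

\begin{proposition}\label{front}
Let $\mathbf c$ be a cutoff, let $n\in\ZZ\setminus\{0\}$, and put $j=j(n)$. Then
\[
\NN_n(w_{\mathbf c})\le
\begin{cases}
\rho,&\mbox{if $\mathbf c\equiv\infty$;}\\
1,&\mbox{if $\mathbf c$ is finite;}\\
\lambda^{1/2},&\mbox{if $\mathbf c$ is finite and $c_{j+1}\ge q^2c_j$.}
\end{cases}
\]
\end{proposition}

\begin{proof}
Write $r=r(n)$, $\ell=\ell(n)$ and $y=r+\ee$. Let $E'\subset E$ be the closed
span of the characters $e^{im\cdot b}$ with $r(m)\preceq y$, and let $E''$ be
that of the characters with $r(m)\succ y$. The function $e^{in\cdot\Phi(b)}$
involves only sites $x\preceq y$. Hence $M_n$ does not change the frequencies
$m_x$ with $x\succ y$. It follows that both $M_n$ and $W_n^{-1/2}$ preserve the
orthogonal decomposition $E=E'\oplus E''$, and we may treat the two summands
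separately.

On $E''$, the symbol of $W_n$ is $\omega(m)$, which is determined by the $m_x$
with $x\succ y$. So $W_n^{-1/2}$ commutes with $M_n$ there. As $j(m)\ge j+1$, the
norm on $E''$ is at most
\[
\sup_{r(m)\succ y}1/\omega(m)\le1/\varphi_{c_{j+1}}(\kappa^{1/4}).
\]
In the three cases, this is at most $\kappa^{-1/4}\le\rho$, at most $1$, and at
most $\lambda\le\lambda^{1/2}$, respectively.

On $E'$, let $G$ be the operator $H_{c_j,c_{j+1}}$ of Section \ref{circle},
acting in the variable $b_y$. If $m_y\ne0$, then $r(m)=y\succ r$, and the symbols
of $W_n$ and $G$ at $m$ are equal. If $m_y=0$, the symbol of $G$ is $1/\omega(n)$,
which is at most that of $W_n$ by (\ref{lower}). Thus $W_n^{-1/2}$ is the product
of $G^{-1/2}$ with a Fourier multiplier of norm at most $1$, and it is enough to
bound $\|G^{-1/2}M_nG^{-1/2}\|$.

Every site $x\ne r$ with $|x-y|\le1$ has first coordinate larger than $j$, so
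that $n_x=0$. Therefore
\[
e^{in\cdot\Phi(b)}=e^{i\ell F_r(b)}\,\chi(b),
\]
where $|\chi|\equiv1$ and $\chi$ does not depend on $b_y$. Fix all variables
other than $b_y$. By (\ref{hyp}), the function $b_y\mapsto e^{in\cdot\Phi(b)}$
satisfies (\ref{psi}). We conclude by applying Lemma \ref{onesite} in the
variable $b_y$ and integrating over the other variables.
\end{proof}

Since $\NN_0'(w_\infty)=\kappa^{-1/4}\le\rho$, Proposition \ref{front} and
(\ref{fibers}) give the inequality
\begin{equation}\label{contract}
\|Uu\|_{w_\infty}\le\rho\,\|u\|_{w_\infty}\quad
\mbox{for all $u\in L^2(\mu)$ with $\int u\,d\mu=0$.}
\end{equation}

\section{Multiplication by local functions}\label{local}

Multiplication by $e^{i\theta_0}$ is not bounded for $\|\cdot\|_{w_\infty}$,
because it can place a new front, with frequency $1$, ahead of a front with very
large frequency. To remove this defect we use a cutoff which grows with the
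distance from the origin, and we follow both ends of the support.

Let $w^+=w_{\mathbf c}$ for the cutoff
\[
c_j=q^{2\max\{j+1,0\}} .
\]
Put $\check n_x=n_{-x}$, and define the admissible weights
\[
w^-(m,n)=w^+(\check m,\check n),\qquad\bar w=(w^+w^-)^{1/2}.
\]
Let $\BB$ be the completion of $\{u\in L^2(\mu):\|u\|_{\bar w}<\infty\}$ for
$\|\cdot\|_{\bar w}$. The constant function $1$ has norm one in $\BB$. The
integral extends to a functional $\mu(\cdot)$ of norm one, and $\Pi u=\mu(u)1$ is
an orthogonal projection.

\begin{proposition}\label{gap}
The operator $U$ extends to $\BB$ with norm one, and
$\|U^t-\Pi\|_{\BB\to\BB}\le\vartheta^t$ for all $t\ge0$, where
$\vartheta=\lambda^{1/4}$.
\end{proposition}

\begin{proof}
Condition (\ref{hyp}) is invariant under the reflection $x\mapsto-x$. So
Proposition \ref{front} applies to $w^-$ as well, with $j(\check n)$ in place of
$j(n)$. Let $n\ne0$. At least one of $j(n)$ and $j(\check n)$ is non-negative,
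and $c_{j+1}=q^2c_j$ for $j\ge0$. Hence
\[
\NN_n(w^+)\,\NN_n(w^-)\le\lambda^{1/2}.
\]
Let $W_n^\pm$ be the multipliers associated to $w^\pm$, and put
$Y(z)=(W_n^+)^{-z/2}(W_n^-)^{-(1-z)/2}$. For trigonometric polynomials $f$ and
$f'$ of norm one in $E$, the function $z\mapsto\langle Y(z)M_nY(z)f,f'\rangle$
is entire and is bounded on the strip $0\le\mathrm{Re}\,z\le1$. Imaginary powers
of $W_n^\pm$ are unitary. So the modulus of this function is at most $\NN_n(w^-)$
if $\mathrm{Re}\,z=0$, and at most $\NN_n(w^+)$ if $\mathrm{Re}\,z=1$. The three
lines theorem at $z=1/2$ gives $\NN_n(\bar w)\le\lambda^{1/4}$.

For $m\ne0$, both of $w^\pm(m,0)$ are at least $1$, and one of them is at least
$\varphi_{q^2}(\kappa^{1/4})\ge1/\lambda$. Thus
$\NN_0'(\bar w)\le\lambda^{1/2}$. By (\ref{fibers}), $U$ has norm at most
$\vartheta$ on the functions of zero mean. Since $U$ preserves the mean and fixes
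the constants, the proposition follows.
\end{proof}

\begin{lemma}\label{mult}
For $f\in L^\infty_R$, multiplication by $f$ extends to $\BB$, with norm at most
$C_R\|f\|_{L^\infty}$, where $C_R=q^{2(R+1)}$.
\end{lemma}

\begin{proof}
For $m\in\ZZ$, let $m'$ be obtained from $m$ by setting to zero all entries in
the slab $|x_1|\le R$. Put $\tilde w(m,n)=\bar w(m',n')$.

If $m$ or $n$ has a non-zero entry in $\{x_1>R\}$, then (\ref{weight}) shows that
$w^+(m,n)=w^+(m',n')$. Otherwise $w^+(m',n')=1$, because $c_j=1$ for $j<0$, while
$w^+(m,n)$ lies between $1/c_R$ and $c_R=C_R$. The symmetric statements hold for
$w^-$. Therefore
\[
C_R^{-1}\,\tilde w\le\bar w\le C_R\,\tilde w .
\]

Expand $u\in L^2(\mu)$ as $\sum_\chi u_\chi\chi$, where $\chi$ runs over the
characters in the variables outside the slab and $u_\chi$ is a function of the
variables in the slab. Then
$\|u\|_{\tilde w}^2=\sum_\chi\tilde w(\chi)\|u_\chi\|_{L^2}^2$, and
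$(fu)_\chi=fu_\chi$. So $\|fu\|_{\tilde w}\le\|f\|_{L^\infty}\|u\|_{\tilde w}$.
Passing from $\bar w$ to $\tilde w$ and back costs a factor $C_R^{1/2}$ each
time.
\end{proof}

\section{Mixing and diffusion for the lattice}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
In (1) and (2) we may assume that $u$ and $v$ have zero mean. Let $w=w_\infty$.
By the Cauchy--Schwarz inequality and (\ref{contract}),
\begin{equation}\label{pairing}
\Bigl|\int U^tu\cdot v\,d\mu\Bigr|\le\rho^t\,\|u\|_w\|v\|_{1/w}.
\end{equation}
The character $e^{i(m\cdot a+n\cdot b)}$ has index $\zeta=(m+n,-m)$ in the
coordinates $(\theta,p)$. Hence $|m|_\infty\le|\zeta|_\infty$ and
$|n|_\infty\le2|\zeta|_\infty$. For $\zeta\ne0$ it follows that
\[
w(m,n)\le\kappa^{1/4}|\zeta|_\infty^{1/2},\qquad
1/w(m,n)\le\kappa^{1/4}(2|\zeta|_\infty)^{1/2}.
\]
So the right hand side of (\ref{pairing}) is at most
$(2\kappa)^{1/4}\rho^t\|u\|_*\|v\|_*$. This proves (1).

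Claim (2) is clear for $t=0$. If $u$ and $v$ depend only on $b$, then
$U^{-1}v=v(a)$ depends only on $a$. For non-zero $m$ and $n$ we have
$w(0,n)\le\kappa^{-1/4}$ and $1/w(m,0)\le\kappa^{-1/4}$. Applying (\ref{pairing})
to $u$ and $U^{-1}v$ at time $t-1$, we get
\begin{equation}\label{angles}
|\Cov(u\circ T^t,v)|\le\kappa^{-1/4}\rho^{t-1}\|u\|_{L^2}\|v\|_{L^2}
\quad\mbox{for $t\ge1$.}
\end{equation}
Since $\kappa^{-1/4}\le\rho$, this proves (2).

For (3), put $s_j=t_j-t_{j-1}$ and regard each $u_j$ as a multiplication operator
on $\BB$. Then
\[
\int\prod_{j=0}^Nu_j\circ T^{t_j}\,d\mu
=\mu\bigl(u_0U^{s_1}u_1U^{s_2}\cdots U^{s_N}u_N1\bigr).
\]
If $U^{s_i}$ is replaced by $\Pi$, the right hand side becomes the product of the
integrals of $\prod_{j<i}u_j\circ T^{t_j}$ and $\prod_{j\ge i}u_j\circ T^{t_j}$.
So the covariance is obtained by replacing $U^{s_i}$ by $U^{s_i}-\Pi$, and (3)
follows from Proposition \ref{gap} and Lemma \ref{mult}. Mixing of all orders
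follows by approximating measurable sets by sets which depend on finitely many
sites.
\end{proof}

\begin{proof}[Proof of Corollary \ref{singular}]
If $u$ depends on the sites $|x|\le R$, then $u\circ T^t$ depends on the sites
$|x|\le R+t$. Hence
$\int u\circ T^t\,d\nu-\int u\,d\mu=\Cov(u\circ T^t,D_{R+t})$. Apply
Theorem~\ref{main}(1), together with $\|D_{R+t}\|_*\le CA^{R+t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diffusion}]
Put $\mathbf F=(F_x)_{x\in\Lambda}$ and $S_t=\sum_{s=0}^{t-1}\mathbf F\circ T^s$.
The $F_x$ have zero mean, and they belong to $L^\infty_R$ for some $R$, as do the
$p_x(0)$, $x\in\Lambda$. By Theorem \ref{main}(3),
\begin{equation}\label{variance}
\int S_t\otimes S_t\,d\mu=t\sigma+O(1),\qquad\int p_x(0)\,S_t\,d\mu=O(1).
\end{equation}
This gives $\int p_x(t)^2d\mu=\sigma_{xx}t+O(1)$.

{\it Convergence to Brownian motion.}
By Lemma \ref{mult}, the operators $U_z=e^{z\cdot\mathbf F}U$ on $\BB$ depend
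holomorphically on $z\in\C^\Lambda$, and
$\mu(U_z^t1)=\int e^{z\cdot S_t}d\mu$. We use Proposition \ref{gap} and analytic
perturbation theory for an isolated simple eigenvalue \cite[Chapter VII]{Ka}.
They provide $\delta>0$ and $\vartheta_1<1$ such that
\begin{equation}\label{perturb}
U_z^t=e^{tP(z)}\Pi_z+O(\vartheta_1^t)\quad\mbox{uniformly for $|z|\le\delta$,}
\end{equation}
where $P(z)$ and $\Pi_z$ are holomorphic, $P(0)=0$ and $\Pi_0=\Pi$. By Cauchy's
estimates we may differentiate (\ref{perturb}) at $z=0$. Comparing with
$\int S_t\,d\mu=0$ and with (\ref{variance}), we find
$P(z)=\frac12z\cdot\sigma z+O(|z|^3)$.

Let $0=\tau_0<\dots<\tau_k\le1$ and $\xi_1,\dots,\xi_k\in\R^\Lambda$. Put
$t_j=\lfloor N\tau_j\rfloor$ and $z_j=i\xi_j/\sqrt N$. Then
\[
\int\exp\Bigl(\sum_{j=1}^kz_j\cdot(S_{t_j}-S_{t_{j-1}})\Bigr)d\mu
=\mu\bigl(U_{z_1}^{t_1-t_0}\cdots U_{z_k}^{t_k-t_{k-1}}1\bigr).
\]
By (\ref{perturb}), this tends to
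$\prod_j\exp(-\frac12(\tau_j-\tau_{j-1})\,\xi_j\cdot\sigma\xi_j)$ as
$N\to\infty$. Since $p_x(0)$ and $\mathbf F$ are bounded, the finite-dimensional
distributions converge to those of Brownian motion. Also by (\ref{perturb}),
$\int e^{z\cdot S_t}d\mu$ is bounded on $|z|\le\delta/\sqrt t$, uniformly in
$t\ge1$. Cauchy's estimates then give $\int|S_t|^4d\mu\le Ct^2$. The increments
are stationary, so tightness follows from Kolmogorov's criterion.

{\it Non-degeneracy.}
Suppose that $\xi\cdot\sigma\xi=0$ for some non-zero $\xi\in\R^\Lambda$, and put
$f=\xi\cdot\mathbf F$. By (\ref{variance}), the sequence $\xi\cdot S_t$ is bounded
in $L^2(\mu)$. Let $v$ be one of its weak limit points. We have
$(1-U)(\xi\cdot S_t)=f-U^tf$, and $U^tf\to0$ weakly by mixing. Therefore
\begin{equation}\label{coboundary}
f=v-Uv .
\end{equation}
Let $r$ be the largest site with $\xi_r\ne0$, and let $y=r+\ee$. Then $f$ is a
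function of the $b_x$ with $x_1\le y_1$. The variable $b_y$ occurs only in the
term $\xi_rF_r$, and this term is not constant in $b_y$, by (\ref{hyp}) with
$\ell=1$ and $k=0$. We shall contradict this.

Fix an integer $R\ge y_1$, and let $w=w_{\mathbf c}$, where $c_j=1$ for $j\le R$
and $c_j=q^2$ for $j>R$. This weight is bounded, and it equals $1$ wherever
$\hat f\ne0$. By (\ref{coboundary}), the Fourier coefficients of $v$ and $Uv$
agree wherever $w\ne1$. Hence
\[
\|Uv\|_w^2-\|Uv\|_{L^2}^2=\|v\|_w^2-\|v\|_{L^2}^2 ,
\]
and so $\|Uv\|_w=\|v\|_w$. On the other hand, $\NN_n(w)\le1$ for all $n$, and
$\NN_n(w)\le\lambda^{1/2}$ if $j(n)=R$, by Proposition \ref{front}. Thus
(\ref{fibers}) forces $v_n=0$ whenever $n\ne0$ and $j(n)=R$.

As $R\ge y_1$ was arbitrary, $v$ does not depend on the $b_x$ with $x_1\ge y_1$.
By (\ref{koopman}), $Uv$ does not depend on the $a_x$ with $x_1\ge y_1$, and
neither does $v=f+Uv$. In particular $v$ depends neither on $a_y$ nor on $b_y$.
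Now integrate (\ref{coboundary}) with respect to $a$. By (\ref{koopman}), we
obtain
\[
f(b)=\int v(a,b)\,da-v_0(b),\quad\mbox{where }v_0(\cdot)=\int v(\cdot,b')\,db' .
\]
Neither term on the right depends on $b_y$. This contradiction shows that
$\sigma$ is positive definite.

{\it The diffusion coefficient.}
The variables $a$ and $b$ are independent, so the terms $t=\pm1$ in the series
for $\sigma_{xx}$ vanish. By (\ref{angles}), and since $2\kappa^{-1/4}\le\rho$,
\[
\bigl|\sigma_{xx}-\|F_x\|_{L^2}^2\bigr|
\le\frac{2\kappa^{-1/4}\rho}{1-\rho}\,\|F_x\|_{L^2}^2
\le\frac{\rho^2}{1-\rho}\,\|F_x\|_{L^2}^2 .
\]
The $2d+1$ terms in (\ref{force}) are pairwise orthogonal, so that
$\|F_x\|_{L^2}^2=dK^2+\|g\|_{L^2}^2$. As $\rho\le\rho_K$, we get
(\ref{quasilinear}).
\end{proof}

\appendix

\section{Checking the oscillation condition}\label{check}

We use the classical bound
\begin{equation}\label{bessel}
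J_k(s)^2\le\frac2{\pi\sqrt{s^2-k^2}}\quad\mbox{for $k\in\Z$ and real $s$ with $|s|>|k|$.}
\end{equation}
It holds because, for $s>k\ge0$, the function
$\sqrt{s^2-k^2}\,(J_k(s)^2+Y_k(s)^2)$ increases with $s$ and tends to $2/\pi$
\cite[\S13.74]{Wa}.

For the forces (\ref{force}) and $y=x\pm\ee$, the function $F_x$ is the sum of
$K\sin(\theta_y-\theta_x)$ and of terms which do not involve $\theta_y$. The left
hand side of (\ref{hyp}) is therefore $J_k(K\ell)^2$. If $|k|\le\frac35K|\ell|$,
then (\ref{bessel}) gives
\[
J_k(K\ell)^2\le\frac5{2\pi K|\ell|}\le\frac5{6K|\ell|}.
\]
This is (\ref{hyp}) with $\kappa=6K/5$.

Next let $K\ge1$, and replace $F_x$ by $F_x+KG_x$. Here $G_x$ is any real $C^2$
function of the $\theta_y$ with $|y-x|\le1$, whose first and second partial
derivatives are bounded by $1/10$. Put $L=K|\ell|$, let $|k|\le L/10$, and let
$\phi$ be the phase $\ell(F_x+KG_x)-k\theta_y$, viewed as a function of
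$\theta_y$.

On the two arcs where $|\cos(\theta_y-\theta_x)|\ge2^{-1/2}$, we have
$|\phi'|\ge L/2$ and $|\phi''|\le2L$. One integration by parts bounds the
integral of $e^{i\phi}$ over these arcs by $O(L^{-1})$. On the other two arcs we
have $|\phi''|\ge L/2$, and van der Corput's lemma \cite[Chapter VIII]{St} gives
the bound $O(L^{-1/2})$. So the left hand side of (\ref{hyp}) is at most $C/L$,
with an absolute constant $C$. Thus (\ref{hyp}) holds with
$\kappa=K\min\{1/5,1/C\}$, which exceeds $52$ when $K$ is large enough.

\end{document}
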